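\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\wh}{\widehat}
\newcommand{\Id}{\mathbf 1}
\newcommand{\bC}{\mathbf C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Square functions for intervals and for the cone]{Square function estimates for arbitrary intervals and for the cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

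\begin{abstract}
We solve two problems on square functions. The first result disproves the 1985 conjecture of Rubio de Francia that the square function of an arbitrary family of disjoint intervals is bounded on $L^2(w)$ for every $A_1$ weight. We also find the exact rate of failure: for $N$ intervals and weights $w=(Mv)^a$, $0<a<1$, the best constant in
$$\sum_I\int|S_If|^2w\le C\int|f|^2w$$
is comparable to $(\log\log N)^a$. The second result concerns functions whose Fourier support lies in the $\de^2$-neighborhood of the light cone in $\R^{n+1}$. For every $n\ge2$, their square function over sectors of aperture $\de$ satisfies an $L^8$ estimate with loss $\de^{-\e}$. The exponent $8$ is sharp in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a family of essentially disjoint regions in frequency space, and let $S_\si f$ be a sharp or smooth Fourier projection of $f$ to $\si\in\Sigma$. A basic problem of Littlewood--Paley theory is to decide when
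\begin{equation}\label{LP}
\Big\|\Big(\sum_{\si\in\Sigma}|S_\si f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p .
\end{equation}
For $p\ge2$, one usually proceeds by duality from a weighted inequality
\begin{equation}\label{FS}
\sum_{\si\in\Sigma}\int|S_\si f|^2w\lesssim\int|f|^2\,\mathcal Mw ,
\end{equation}
where $\mathcal M$ is a maximal operator. For smooth projections to congruent boxes, \eqref{FS} is classical (see \cite{Co}), and on the line one can take for $\mathcal M$ the Hardy--Littlewood operator. Gan and Wu \cite{GW} rely on this in their work on conical regions, where part of the argument serves to make the boxes congruent.

This paper answers two questions. Does the weighted inequality survive without congruence, at least for $A_1$ weights? And how large can $p$ be in \eqref{LP} when $\wh f$ lives near a light cone of any dimension?

\subsection{First result}
For an interval $I\subset\R$ let $S_If=(\Id_I\wh f\,)^\vee$. Let $M$ be the uncentered Hardy--Littlewood maximal operator. A weight $w$ is in $A_1$ if $Mw\le Cw$ almost everywhere. By Coifman and Rochberg \cite{CR}, if $Mv$ is finite almost everywhere and $0<a<1$, then $(Mv)^a\in A_1$ with a constant depending only on $a$. Conversely, every $A_1$ weight is comparable to a weight of this form.

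Rubio de Francia \cite{RdF} proved that the square function of any family $\Omega$ of disjoint intervals is bounded on $L^p$ for $2\le p<\infty$, and on $L^p(w)$ for $2<p<\infty$ and $w\in A_{p/2}$. He conjectured \cite[\S6]{RdF} the endpoint of the weighted result:
\begin{equation}\label{conj}
\sum_{I\in\Omega}\int|S_If|^2w\le C\int|f|^2w\qquad\text{for every }w\in A_1 ,
\end{equation}
with $C$ independent of $f$. See also \cite[Chapter 8]{Du}. The closest earlier work known to us is that of Di Plinio, Fl\'orez-Amatriain, Parissis and Roncal \cite{DFPR}. They proved the weak type version of \eqref{conj}, the conjecture for radially decreasing weights, and its Walsh analogue in full.

\begin{theorem}\label{false}
There are a function $v\ge0$, with $Mv$ finite everywhere, and a family $\Omega$ of disjoint intervals, such that \eqref{conj} fails for $w=(Mv)^a$ for every $0<a<1$. In particular, Rubio de Francia's conjecture is false.
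\end{theorem}

By Jensen's inequality, the $A_1$ constant of $(Mv)^a$ tends to $1$ as $a\to0$. So the conjecture fails for weights with constant arbitrarily close to $1$. The failure is very slow, and we can determine its rate.

\begin{theorem}\label{rate}
Let $0<a<1$ and $N\ge16$. Let $C_a(N)$ be the least constant for which \eqref{conj} holds for all families of at most $N$ disjoint intervals and all weights $w=(Mv)^a$. Then
$$C_a(N)\sim_a(\log\log N)^a .$$
\end{theorem}

\begin{remark}
The counterexample also works for smooth projections (Remark \ref{smooth}). It shows that \eqref{FS} fails with $\mathcal Mw=(Mw^r)^{1/r}$ for every $r<\infty$. It also transfers to the planar sectors $\{\xi_2>0,\ \xi_1/\xi_2\in I\}$ with the weight $w(x_1)$, which is uniformly $A_1$ on all lines. For this, test on $f(x_1)\chi(x_2/R)e^{2\pi ix_2}$ and let $R\to\infty$.
\end{remark}

\begin{remark}
A function can vanish on an interval while its low frequency part is concentrated in the middle of that interval. The low frequency part then carries only a tiny share of the energy. We use a Riesz product to collect this share at very many scales. The accumulation recalls the fractal uncertainty principle \cite{BDy}, and the building block is a polynomial familiar from the filters of Daubechies \cite{Da}. For the upper bound we build kernels of compact support. This permits the layer cake argument that is available in the Walsh model (compare \cite{DFPR}).
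\end{remark}

\subsection{Second result}
Let $n\ge2$ and
$$\Gamma=\{\xi\in\R^{n+1}:\ \xi_1^2+\dots+\xi_n^2=\xi_{n+1}^2,\ 1/2\le|\xi_{n+1}|\le1\}.$$
Let $\{\Delta_j\}$ be finitely overlapping $\de$-balls in the sphere $\mathbb S^n$. Let $\psi_j$ be supported in $\Delta_j$, with $|\nabla^l\psi_j|\lesssim_l\de^{-l}$, and put $T_jf=(\psi_j(\xi/|\xi|)\wh f(\xi))^\vee$.

For general $f$, the square function of $\{T_j\}$ is bounded on $L^4$ with a logarithmic loss \cite{Co,DP,GW}, and $4$ is the limit. Gan and Wu \cite{GW} discovered that for $n=2$ the limit rises to $8$ if $\wh f$ is supported in the neighborhood $N_{\de^2}(\Gamma)$. They apply the $L^4$ reverse square function estimate of Guth, Wang and Zhang \cite{GWZ} to pieces of $\sum_j|T_jf|^2$, which doubles its exponent.

The reverse estimate in $\R^{n+1}$ has critical exponent $2n/(n-1)$. It was recently deduced by Temur \cite{Te} from OpenAI's proof of the local smoothing conjecture. Doubling suggests the exponent $4n/(n-1)$, which tends to $4$. In fact the correct exponent does not depend on the dimension.

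\begin{theorem}\label{L8}
Let $n\ge2$. If $f$ is a Schwartz function with $\supp\wh f\subset N_{\de^2}(\Gamma)$, then for every $\e>0$,
\begin{equation}\label{L8est}
\Big\|\Big(\sum_j|T_jf|^2\Big)^{1/2}\Big\|_{L^8(\R^{n+1})}\le C_\e\de^{-\e}\|f\|_{L^8(\R^{n+1})}.
\end{equation}
For every $n\ge2$, the same estimate fails on $L^p$ when $p>8$.
\end{theorem}

\begin{remark}
The only deep input is the decoupling theorem of Bourgain and Demeter \cite{BD} for the cone in $\R^3$. Neither \cite{GWZ} nor local smoothing is used, so the proof is new for $n=2$ as well. From \cite{GW} we take the high--low decomposition in the radial frequency. We combine it with a broad--narrow argument in the manner of Bourgain and Guth \cite{BG}, and with a weighted form of refined decoupling (see \cite{GIOW,CLPY}). Related estimates for planks appear in the work of Harris \cite{Ha} on projections.
\end{remark}

Section \ref{lower} contains the proof of Theorem \ref{false} and of the lower bound in Theorem \ref{rate}. The upper bound is proved in Section \ref{upper}. Section \ref{cone}, which is independent of these two, proves \eqref{L8est}. The example for $p>8$ is in the Appendix.

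We write $e(t)=e^{2\pi it}$, $\|t\|=\dist(t,\Z)$ for real $t$, and $m(D)f=(m\wh f\,)^\vee$.

\section{Proof of the lower bound}\label{lower}

\begin{proposition}\label{example}
There are constants $c,C>0$ with the following property. For every integer $K\ge2$, there exist a family $\Omega$ of at most $\exp\exp(CK)$ disjoint bounded intervals, a nonzero bounded function $f$ supported in $[0,1]$, and a finite family $\mathcal G$ of disjoint intervals in $[-\frac14,\frac54]$, such that
\begin{equation}\label{two}
\sum_{I\in\Omega}\int_E|S_If|^2\ge c\|f\|_2^2,\qquad
\sum_{J\in\mathcal G}\int_J|f|^2\le\frac2K\|f\|_2^2 .
\end{equation}
Here $E=\bigcup_{J\in\mathcal G}J^\circ$, and $J^\circ$ is the interval concentric with $J$ of length $|J|/2K$.
\end{proposition}

\begin{proof}
\emph{The building block.} Put
$$\psi(z)=\sum_{j=0}^{K-1}z^j,\qquad Q(z)=(1-z)^{3K}\sum_{j=0}^{3K-1}\binom{3K+j-1}{j}z^j,\qquad U=\psi Q=\sum_jc_jz^j .$$
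The sum in $Q$ is a Taylor polynomial of $(1-z)^{-3K}$, so $Q(z)=1+O(z^{3K})$. Hence $c_j=1$ for $0\le j<K$, and all other nonzero coefficients have $3K\le j<7K$. The binomial coefficients in $Q$ add up to $\binom{6K-1}{3K-1}\le4^{3K}$, so
$$|Q(z)|\le(4|1-z|)^{3K}\qquad(|z|=1).$$
Let $\si=\sum|c_j|^2$ and $m=\lfloor\si/K\rfloor$. Then $1\le m\le8^{6K}$. Put $b=1/120$. We have $|Q(e(t))|\le8^{-K}$ for $\|t\|\le2b$, and $|\psi(e(t))|\ge K/2$ for $\|t\|\le b/2K$. Integrating over one period gives
\begin{equation}\label{block}
\int_{\|t\|\le2b}|U(e(t))|^2dt\le1,\qquad\int_{\|t\|\le b/2K}|\psi(e(t))|^2dt\ge\frac{bK}4 .
\end{equation}

\emph{The function and the intervals.} Let $B\ge100K$ be an integer. We will let $B\to\infty$ with $K$ fixed. Define
$$u(x)=\prod_{l=1}^mU(e(B^lx)),\qquad f=u\Id_{[0,1]} .$$
For $1\le l\le m$ and integers $\mathbf j=(j_{l+1},\dots,j_m)\in[3K,7K)^{m-l}$, let
$$I_{l,\mathbf j}=\sum_{i>l}j_iB^i+B^l[-K,2K].$$
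These intervals form $\Omega$. There are at most $(4K)^m\le\exp\exp(CK)$ of them.

They are disjoint. Indeed, an interval $I_{l',\mathbf j'}$ with $l'<l$ lies in $B^{l+1}\Z+B^l[3K-1,7K]$, which misses $I_{l,\mathbf j}$. Distinct intervals with the same $l$ differ by a nonzero multiple of $B^{l+1}$.

The frequencies of $u$ are the numbers $\sum_ij_i'B^i$ with all $c_{j_i'}\ne0$. Such a number lies in the middle third of $I_{l,\mathbf j}$ if $j_l'<K$ and $j_i'=j_i$ for all $i>l$. Otherwise it is at distance at least $B$ from $I_{l,\mathbf j}$. The Fourier transform of $\Id_{[0,1]}$ has $L^2$ norm $O(B^{-1/2})$ outside $[-B/2,B/2]$. The number of frequencies and their coefficients do not depend on $B$. Therefore $S_If=u_I\Id_{[0,1]}+o(1)$ in $L^2$ for each $I\in\Omega$, where
$$|u_{I_{l,\mathbf j}}(x)|=\prod_{i>l}|c_{j_i}|\cdot|\psi(e(B^lx))|\prod_{i<l}|U(e(B^ix))| .$$
Since $\sum_{j\ge3K}|c_j|^2=\si-K$, we get
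\begin{equation}\label{sq}
\sum_{\mathbf j}|u_{I_{l,\mathbf j}}(x)|^2=(\si-K)^{m-l}\,|\psi(e(B^lx))|^2\prod_{i<l}|U(e(B^ix))|^2 .
\end{equation}

\emph{The gaps.} For $1\le l\le m$, call the intervals $B^{-l}[k-b,k+b]$, $k\in\Z$, the gaps of generation $l$. Let $\mathcal G$ consist of the gaps that meet $[0,1]$ and meet no gap of an earlier generation. They are disjoint. The set $E$ contains
$$E_l=\{x\in[0,1]:\ \|B^lx\|\le b/2K,\ \ \|B^ix\|>2b\text{ for }1\le i<l\},$$
because $B^ix$ varies by at most $2b/B<b$ on a gap of generation $l>i$.

For bounded $1$-periodic functions $F_l$, we have
$$\int_0^1\prod_{l=1}^mF_l(B^lx)\,dx\longrightarrow\prod_{l=1}^m\int_0^1F_l\qquad(B\to\infty).$$
This is clear for trigonometric polynomials, and follows in general by approximation in $L^m$. In particular $\|f\|_2^2\to\si^m$. By \eqref{block},
$$\limsup_{B\to\infty}\sum_{J\in\mathcal G}\int_J|f|^2\le m\si^{m-1}\le\si^m/K .$$
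Now integrate \eqref{sq} over $E_l$ and sum over $l$. Using \eqref{block} and $\si-1\ge\si-K$, we find
$$\liminf_{B\to\infty}\sum_{I\in\Omega}\int_E|S_If|^2\ge m\,\frac{bK}4\,(\si-K)^{m-1}\ge\frac b8\Big(1-\frac1m\Big)^{m-1}\si^m\ge\frac b{24}\,\si^m .$$
Here we used $\si/2\le mK\le\si$. So \eqref{two} holds for large $B$.
\end{proof}

\begin{remark}\label{smooth}
The proof is unchanged if $S_I$ is replaced by any multiplier that is bounded by $1$, is supported in $I$, and equals $1$ on the middle half of $I$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{false} and of the lower bound in Theorem \ref{rate}]
Let $v=K\Id_E$. Then $\int_Jv=|J|/2$ for $J\in\mathcal G$. If an interval $I$ meets $J^\circ$ and is not contained in $J$, then $|I\cap J|\ge|J|/4$, and so $\int_{I\cap J}v\le2|I\cap J|$. It follows that
\begin{equation}\label{Mv}
Mv\le K\ \text{ on }\bigcup_{J\in\mathcal G}J,\qquad Mv\le2\ \text{ elsewhere}.
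\end{equation}
By \eqref{two}, $\int|f|^2Mv\le4\|f\|_2^2$. Thus, by H\"older's inequality and \eqref{two},
\begin{equation}\label{gain}
\int|f|^2(Mv)^a\le4\|f\|_2^2,\qquad\sum_{I\in\Omega}\int|S_If|^2(Mv)^a\ge cK^a\|f\|_2^2 .
\end{equation}
For large $N$, take $K\sim\log\log N$. For bounded $N$, use $C_a(N)\ge1$. This proves the lower bound.

For Theorem \ref{false}, translate the $K$-th example by $2K$, for every $K\ge2$. Modulate the examples so that their families of intervals are mutually disjoint. Let $\Omega$ be the union of these families, and let $v$ be the sum of the translated functions $K\Id_E$. All the selected gaps are disjoint. The argument for \eqref{Mv} therefore gives $Mv\le K$ on the gaps of the $K$-th example, and $Mv\le2$ outside all gaps. Hence \eqref{gain} holds for the $K$-th function, for every $K$.
\end{proof}

\section{Proof of the upper bound}\label{upper}

Fix $w=(Mv)^a$ and a family $\Omega$ of at most $N$ disjoint intervals, other than $\{\R\}$. Constants in this section may depend on $a$. For an interval $I$, we write $\lambda I$ for its concentric dilate.

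Since $w\in A_1\subset A_2$, the operators $S_I$ are uniformly bounded on $L^2(w)$ \cite{HMW}. Also, by \cite{Ku} and modulation invariance, for every $z\in\R$ we have
\begin{equation}\label{kurtz}
\|g\|_{L^2(w)}^2\sim\sum_{j\in\Z}\sum_\pm\|S_{z\pm[2^j,2^{j+1})}\,g\|_{L^2(w)}^2 .
\end{equation}

Let $Z$ be the set of finite endpoints of the intervals in $\Omega$, so that $1\le\#Z\le2N$. Let $\mathcal W$ be the family of maximal dyadic intervals $\om$ with $\dist(\om,Z)\ge100|\om|$. These partition $\R\setminus Z$ and satisfy $\dist(\om,Z)\le201|\om|$. The dilates $50\om$ have bounded overlap.

Split each bounded $I\in\Omega$ into two halves, and apply \eqref{kurtz} to each half, or to each half-line in $\Omega$, with $z$ its endpoint in $Z$. Every resulting interval meets $O(1)$ members of $\mathcal W$, and conversely. Hence
\begin{equation}\label{whitney}
\sum_{I\in\Omega}\|S_If\|_{L^2(w)}^2\lesssim\sum_{\om\in\mathcal W}\|S_\om f\|_{L^2(w)}^2 .
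\end{equation}

We now replace $S_\om$ by convolution with a compactly supported kernel. Its Fourier transform has tails, which add up over the scales. By placing zeros at medians of $Z$, we arrange that only $O(\log N)$ scales matter at each frequency. Tails of size $1/\log N$ are then harmless.

\begin{lemma}\label{kernels}
There are $L\sim\log\log N$ and functions $\kappa_\om\in L^1(\R)$, $\om\in\mathcal W$, such that:
\begin{enumerate}
\item $\kappa_\om$ is supported in $\{|x|\le2L/|\om|\}$;
\item on $2\om$ we have $\wh\kappa_\om\gtrsim1$ and $|(\wh\kappa_\om)^{(i)}|\lesssim|\om|^{-i}$ for $i=0,1,2$;
\item $\sum_\om|\wh\kappa_\om|^2\lesssim1$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=C+\lceil\log_2\log N\rceil$, where $C\ge48$ is a large integer. Put $s(\xi)=(\sin\pi\xi/\pi\xi)^2$. Then $s^\vee$ is supported in $[-1,1]$, and
$$0\le s\le\min\{1,(\pi\xi)^{-2}\},\qquad1-s(\xi)\lesssim\min\{\xi^2,|\xi|\}.$$
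Let $\beta=\Id_{[-2,2]}*s^L/\int s^L$. Then $0\le\beta\le1$. Since $\int s^L\gtrsim L^{-1/2}$, we have $\beta\ge1/2$ and $|\beta'|+|\beta''|\lesssim1$ on $[-1,1]$. Moreover,
\begin{equation}\label{tail}
\beta(\xi)\lesssim L^{1/2}|\xi|^{-2L}\lesssim2^{-L}|\xi|^{-2}\qquad(|\xi|\ge3).
\end{equation}

For a dyadic interval $J$ with $3J\cap Z\neq\emptyset$, let $z_J\in Z$ be a median of $3J\cap Z$. Every interval containing more than half of $3J\cap Z$ contains $z_J$. Let $c_\om$ be the center of $\om$. Let $\mathcal J(\om)$ be the finite set of dyadic intervals $J$ such that
$$|J|\ge|\om|,\qquad3|J|\le\dist(c_\om,J)\le8|J|,\qquad3J\cap Z\ne\emptyset .$$
It has at most $12$ members of each length. With $t(J)=1+\log_2(|J|/|\om|)$, define
$$\Pi_\om(\xi)=\prod_{J\in\mathcal J(\om)}\Big(1-s\Big(\frac{\xi-z_J}{|J|}\Big)^{t(J)}\Big),\qquad
\wh\kappa_\om(\xi)=\beta\Big(\frac{\xi-c_\om}{|\om|}\Big)\Pi_\om(\xi).$$

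We have $0\le\Pi_\om\le1$. Since $12\sum_{t\ge1}t2^{1-t}=48$, the inverse Fourier transform of $\Pi_\om$ is supported in $\{|x|\le48/|\om|\}$. This gives (1). By Bernstein's inequality, it also gives the derivative bounds in (2). For $\xi\in2\om$ and $J\in\mathcal J(\om)$ we have $|\xi-z_J|\ge|J|$. So $\Pi_\om(\xi)\ge\prod_{t\ge1}(1-\pi^{-2t})^{12}$, which completes (2).

For (3), fix $\xi\notin Z$. The intervals with $\xi\in50\om$ contribute $O(1)$. Let $J_j$ be the dyadic interval of length $2^j$ containing $\xi$, and let $n_j=\#(3J_j\cap Z)$. Put
$$\epsilon_j=2^{-j}|\xi-z_{J_j}|\ \text{ if }n_j\ge1,\qquad\epsilon_j=1\ \text{ if }n_j=0.$$
Let $\mathcal W_j$ be the set of $\om$ with $\xi\notin50\om$ and $4\cdot2^j\le|\xi-c_\om|<8\cdot2^j$. If $\om\in\mathcal W_j$ and $n_j\ge1$, then $J_j\in\mathcal J(\om)$, and so $\Pi_\om(\xi)\lesssim t(J_j)\epsilon_j$. Together with \eqref{tail}, this gives in all cases
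$$\wh\kappa_\om(\xi)\lesssim2^{-L}\,2^{-j}|\om|\,\epsilon_j\qquad(\om\in\mathcal W_j).$$
By disjointness, $\sum_{\om\in\mathcal W_j}|\om|\lesssim2^j$. It therefore suffices to prove
\begin{equation}\label{median}
\sum_{j:\,\mathcal W_j\ne\emptyset}\epsilon_j\lesssim\log N .
\end{equation}

If $\mathcal W_j\ne\emptyset$ and $n_j=0$, then $\dist(\xi,Z)\sim2^j$. This happens for $O(1)$ values of $j$. Next, $n_j$ is nondecreasing in $j$. Fix $i\ge0$, and let $j_i$ be the first index with $n_{j_i}\ge2^i$, if there is one. If $2^i\le n_j<2^{i+1}$, then $3J_{j_i}$ contains more than half of $3J_j\cap Z$. It thus contains $z_{J_j}$, and $\epsilon_j\le2^{1+j_i-j}$. These $j$ contribute at most $4$. As $2^i\le2N$, we obtain \eqref{median}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{rate}]
Let $\varphi_\om$ be a smooth bump function equal to $1$ on $\om$ and supported in $2\om$. By Lemma \ref{kernels}(2), the inverse Fourier transform of $\varphi_\om/\wh\kappa_\om$ is bounded by a constant times $\rho_\om(x)=|\om|(1+|\om||x|)^{-2}$. The boundedness of $S_\om$ on $L^2(w)$ and the Cauchy--Schwarz inequality give
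\begin{equation}\label{invert}
\|S_\om f\|_{L^2(w)}^2\lesssim\int|\kappa_\om*f|^2\,w_\om,\qquad w_\om=\rho_\om*w .
\end{equation}

We claim that there is $A\lesssim L^a$ such that
\begin{equation}\label{harnack}
w_\om(x)\le Aw(y)\qquad\text{whenever }|x-y|\le2L/|\om| .
\end{equation}
It is enough to bound the average of $w$ over each interval $J\ni x$ with $|J|\ge1/|\om|$. Apply Kolmogorov's inequality to $v\Id_{3J}$, and estimate the maximal function of the rest of $v$ pointwise on $J$. This gives
$$\frac1{|J|}\int_J(Mv)^a\lesssim\Big(\sup_{J'\supset J}\frac1{|J'|}\int_{J'}v\Big)^a .$$
Each such $J'$ lies in an interval of length at most $3L|J'|$ containing $y$. So the supremum is at most $3L\,Mv(y)$, and \eqref{harnack} follows.

Let $\lambda>0$. If $w_\om(x)>A\lambda$, then \eqref{harnack} and Lemma \ref{kernels}(1) show that
$$\kappa_\om*f(x)=\kappa_\om*(f\Id_{\{w>\lambda\}})(x).$$
By Lemma \ref{kernels}(3) and Plancherel's theorem,
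\begin{align*}
\sum_\om\int|\kappa_\om*f|^2w_\om&=A\int_0^\infty\sum_\om\int_{\{w_\om>A\lambda\}}|\kappa_\om*f|^2\,dx\,d\lambda\\
&\lesssim A\int_0^\infty\int_{\{w>\lambda\}}|f|^2\,dx\,d\lambda=A\int|f|^2w .
\end{align*}
Combine this with \eqref{whitney} and \eqref{invert}.
\end{proof}

\section{\texorpdfstring{$L^8$}{L8} square function estimate in all dimensions}\label{cone}

\subsection{A version suited to induction}
Write $\xi=(\xi_0,\xi',\xi_n)\in\R\times\R^{n-1}\times\R$. Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle\xi,\xi\rangle=\xi_0\xi_n-|\xi'|^2$. For $a\in\R^{n-1}$ and $r>0$, put
$$\Phi(a)=(1,a,|a|^2),\qquad A_{a,r}\xi=(\xi_0,\ \xi_0a+r\xi',\ \xi_0|a|^2+2ra\cdot\xi'+r^2\xi_n).$$
We will use the identities
$$A_{a,r}A_{b,s}=A_{a+rb,rs},\qquad\langle A_{a,r}\xi,A_{a,r}\xi\rangle=r^2\langle\xi,\xi\rangle,\qquad\langle\Phi(a),\Phi(b)\rangle=\tfrac12|a-b|^2 .$$
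Our model for the neighborhood of the cone is
$$\Gamma_\de=\{\xi:\ 1\le\xi_0\le2,\ \ \xi'/\xi_0\in[-1,1]^{n-1},\ \ |\langle\xi,\xi\rangle|\le\de^2\}.$$
As in \cite{GW}, we also cut the sectors in the radial direction.

\begin{definition}
Let $0<\de\le\ga\le1$ and $\Lambda_a=A_{a,1}\diag(\ga,\de,\dots,\de)$. A \emph{$(\de,\ga)$-family} consists of multipliers $m_{a,j}(\xi)=b_{a,j}(\Lambda_a^{-1}\xi)$, where $j\in\Z$ and the \emph{centers} $a$ form a $\de$-separated subset of $[-1,1]^{n-1}$. We require that $b_{a,j}(\zeta)$ is smooth and supported in $\{|\zeta_0-j|\le1,\ |\zeta'|\le1\}$, with $|\partial^\alpha b_{a,j}|\le1$ for $|\alpha|\le n+1$.

For a Schwartz function $f$ with $\supp\wh f\subset\Gamma_\de$, write
$$g_a=\sum_j|m_{a,j}(D)f|^2,\qquad g=\sum_ag_a .$$
We call $g$ the \emph{square sum} of the family. Let $\bC(L)$ be the least constant such that $\|g\|_4\le\bC(L)\|f\|_8^2$ for all such $f$ and all $(\de,\ga)$-families with $\ga/\de\le L$.
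\end{definition}

\begin{theorem}\label{general}
For every $\e>0$ and $L\ge1$, we have $\bC(L)\lesssim_\e L^\e$.
\end{theorem}

This implies \eqref{L8est}. Indeed, we may assume that $\de$ is small. After a smooth partition of unity into $O(1)$ pieces and a linear change of variables, $\wh f$ is supported in $\Gamma_{C\de}$. On this set, after a partition of unity in $\xi_0$, the multipliers of the $T_j$ agree with constant multiples of $O(1)$ many $(C\de,1)$-families.

From now on $\supp\wh f\subset\Gamma_\de$. If $\xi\in\Gamma_\de\cap\supp m_{a,j}$, then $A_{a,\de}^{-1}\xi\in[-2,2]^{n+1}$. Consequently,
\begin{equation}\label{support}
\supp\wh{g_a}\subset A_{a,\de}[-4,4]^{n+1}\cap\Lambda_a[-4,4]^{n+1}.
\end{equation}

\subsection{Preliminary estimates}
Fix a smooth function $\chi$ supported in $[-1,1]$ with $\sum_i\chi(t-i)=1$. For $\de\le s\le\ga$, put
$$G_a^s=\sum_{j,i}|\chi(D_0/s-i)\,m_{a,j}(D)f|^2 .$$
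After sorting by $j$ modulo $5$, the multipliers here form constant multiples of five $(\de,s)$-families. Suppose that $\mu$ is supported in $\{|\xi_0|\le4s\}$ and that its kernel $\mu^\vee$ is a finite measure. Then
\begin{equation}\label{split}
|\mu(D)g_a|\lesssim|\mu^\vee|*G_a^s .
\end{equation}
To see this, expand each square in $g_a$ as a sum over $i,i'$. The operator $\mu(D)$ kills the terms with $|i-i'|>6$.

\begin{lemma}\label{orth}
Let $\Theta(x)=\de^{n+1}(1+\de|x|)^{-2n-2}$. Every square sum satisfies $\Theta*g\lesssim\Theta*|f|^2$. Moreover, $\bC(L)\lesssim L$.
\end{lemma}

\begin{proof}
First let $\ga=\de$. Inserting a cutoff in $\zeta_n$, we may assume that the multipliers $m_k$ of the family are supported in finitely overlapping balls of radius $O(\de)$. If $\sum|c_k|^2=1$, then Plancherel's theorem and the derivative bounds give $\int|\sum c_km_k^\vee|^2\Theta^{-1}\lesssim1$. By duality and Cauchy--Schwarz, $g\lesssim\Theta*|f|^2$.

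For general $\ga$, we have $g\lesssim(\ga/\de)\sum_aG_a^\de$, which gives $\bC(L)\lesssim L$. Finally, $\Theta$ is comparable to a positive function with Fourier support in $\{|\xi|\le\de\}$. So \eqref{split} yields
$$\Theta*g\lesssim\Theta*\sum_aG_a^\de\lesssim\Theta*\Theta*|f|^2\lesssim\Theta*|f|^2 .\qedhere$$
\end{proof}

\begin{lemma}\label{four}
Let $g^1,\dots,g^4$ be the square sums of four $(\de,\ga)$-families. Suppose that $|\Phi(a_1)\wedge\dots\wedge\Phi(a_4)|\ge\nu>0$ whenever each $a_i$ is a center of the $i$-th family. Then $\int g^1g^2g^3g^4\lesssim\nu^{-1}\|f\|_8^8$.
\end{lemma}

\begin{proof}
By \eqref{support}, $g_a\lesssim\om_a*g_a$, where
$$\om_a(x)=\frac\ga\de\big(1+\ga|x\cdot\Phi(a)|\big)^{-2}\Theta(x).$$
Let $Q$ be a cube of side $1/\de$ and center $x_Q$. Using the four functions $x\cdot\Phi(a_i)$ as coordinates, we obtain
$$\frac1{|Q|}\int_Q\prod_{i=1}^4\om_{a_i}(x-y_i)\,dx\lesssim\nu^{-1}\prod_{i=1}^4\Theta(x_Q-y_i).$$
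Integrate against $\prod_ig^i_{a_i}(y_i)$, and sum over the centers and over a tiling by cubes $Q$. This gives $\int\prod_ig^i\lesssim\nu^{-1}\int\prod_i\Theta*g^i$. Now apply Lemma \ref{orth}.
\end{proof}

Below, a \emph{cube} is a dyadic cube in $\R^{n-1}$ meeting $[-1,1]^{n-1}$. If $J$ has center $c$ and side $r$, let $A_J=A_{c,r}$, and let $f_J$ be defined by
$$\wh{f_J}(\xi)=\phi\big((\xi'/\xi_0-c)/r\big)\wh f(\xi).$$
Here $\phi$ is smooth, equals $1$ on $[-2,2]^{n-1}$, and is supported in $[-3,3]^{n-1}$. Interpolation between $L^2$ and $L^\infty$ shows that, for each $r$,
\begin{equation}\label{lp}
\sum_{J\text{ of side }r}\|f_J\|_8^8\lesssim\|f\|_8^8 .
\end{equation}

\begin{lemma}\label{rescale}
Let $J$ have center $c$ and side $r$, where $\de/\ga\le r\le1/4$. Then $m_{a,j}(D)f=m_{a,j}(D)f_J$ for $a\in J$. The substitution $\xi=A_{c,3r}\widetilde\xi$ turns $\wh{f_J}$ into a function supported in $\Gamma_{\de/3r}$. It turns $\{m_{a,j}:a\in J\}$ into a $(\de/3r,\ga)$-family with centers $(a-c)/3r$.
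\end{lemma}

\begin{proof}
On $\Gamma_\de\cap\supp m_{a,j}$ we have $|\xi'/\xi_0-a|\le\de\le r$. This gives the first claim. The others follow from the identities for $A_{a,r}$. The new symbols are $b_{a,j}(\zeta_0,\zeta',3r\zeta_n)$.
\end{proof}

\subsection{A weighted decoupling inequality}
We use \cite[Theorem 1.2]{BD} in the following form. Suppose that functions $F_i$ on $\R^3$ have Fourier supports in the $O(K^{-2})$-neighborhood of a fixed truncated circular cone, and in finitely overlapping sectors of angle $O(K^{-1})$. Then
\begin{equation}\label{BD}
\Big\|\sum_iF_i\Big\|_6\lesssim_\e K^\e\Big(\sum_i\|F_i\|_6^2\Big)^{1/2}.
\end{equation}
By Fubini's theorem and Minkowski's inequality, the same holds in $\R^{n+1}$ if the images of the Fourier supports under a linear map onto $\R^3$ have this form.

Let $J$ have center $c$ and side $r$, and let $K$ be dyadic. Four subcubes $J_1,\dots,J_4$ of side $r/K$ are \emph{transverse in $J$} if
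$$|\Phi(b_1)\wedge\dots\wedge\Phi(b_4)|\ge1/K\qquad\text{whenever }c+rb_i\in J_i .$$

\begin{proposition}\label{wd}
Given $\e,C_0,E>0$, there is a dyadic $K$ with the following property. Let $\rho\le1/4$ be dyadic. For each cube $\tau$ of side $\rho$, suppose that $\wh{h_\tau}$ is supported in $A_\tau([1,4]\times[-C_0,C_0]^n)$, and that
$$|h_\tau|\le W_\tau,\qquad W_\tau(x+z)\le(1+|A_\tau^Tz|)^EW_\tau(x).$$
Let $h_J,W_J$ be the sums over $\tau\subset J$, and let $h,W$ be the full sums. Let $\mathcal B_J$ be the sum of $\int W_{J_1}W_{J_2}W_{J_3}W_{J_4}$ over the quadruples transverse in $J$. Then
$$\int|h|^6W^{-2}\lesssim\rho^{-\e}\Big(\sum_\tau\int W_\tau^4+\sum_J\mathcal B_J\Big),$$
where $J$ runs over the cubes of side between $K\rho$ and $1/4$. The constant depends only on $n,\e,C_0,E$.
\end{proposition}

\begin{proof}
We discard the $\tau$ with $W_\tau\equiv0$. We will choose a large dyadic $K_1$, and then a much larger $K$. Replacing $W_\tau$ by
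$$\sup_zW_\tau(x+z)(1+K^{-2}|A_\tau^Tz|)^{-E}$$
increases it by a factor of at most $K^{2E}$. So we may assume that
\begin{equation}\label{slow}
W_\tau(x+z)\le(1+K^{-2}|A_\tau^Tz|)^EW_\tau(x).
\end{equation}
Put $\Psi_J=\int|h_J|^6W_J^{-2}$. We claim that if $J$ has side $r\ge K\rho$, then
\begin{equation}\label{step}
\Psi_J\le C\sum_{J^*}\Psi_{J^*}+C_{K_1}K^{\e/2}\sum_{J'}\Psi_{J'}+C_K\mathcal B_J .
\end{equation}
Here $J^*$ and $J'$ run over the subcubes of $J$ of side $r/K_1$ and $r/K$, respectively, and $C$ does not depend on $K_1$ or $K$.

Assume \eqref{step}, and choose $K_1$ and $K$ so that $CK_1^{-\e}+C_{K_1}K^{-\e/2}\le1/2$. Let $\mathcal R_J$ be the sum of $\int W_\tau^4$ over $\tau\subset J$ and of $\mathcal B_I$ over the cubes $I\subset J$ of side at least $K\rho$. For $r<K\rho$, we have $\Psi_J\le\int W_J^4\lesssim_K\mathcal R_J$. Induction on $r$ now gives $\Psi_J\lesssim_K(r/\rho)^\e\mathcal R_J$. Summing over the $O(1)$ cubes of side $1/4$ proves the proposition.

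To prove \eqref{step}, make the linear change of variables that turns $A_J$ into the identity. The cubes $J'$ then have $K^{-1}$-separated centers $b\in[-1,1]^{n-1}$. The matrices $A_I^{-1}A_\tau$, $\tau\subset I$, are uniformly bounded. Hence
\begin{equation}\label{child}
\supp\wh{h_{J'}}\subset A_{b,1/K}([1,4]\times[-C,C]^n),
\end{equation}
and by \eqref{slow}, $W_I(x+z)\lesssim(1+K^{-2}|z|)^EW_I(x)$ for every cube $I\subset J$.

Take a nonzero Schwartz function $\varphi$ with Fourier support in the unit ball. Put $\varphi_y(x)=K^{-(n+1)/3}\varphi((x-y)/K^2)$ and
$$X_I(y)=W_I(y)^{-2}\|h_I\varphi_y\|_6^6 .$$
Then $\int X_I(y)\,dy\sim\Psi_I$ and $X_J(y)\lesssim W_J(y)^4$, with constants independent of $K$. So it is enough to bound $X_J(y)$ for fixed $y$.

Call $J'$ \emph{significant} if $W_{J'}(y)\ge K^{-3n}W_J(y)$. There are at most $K^n$ cubes $J'$. By H\"older's inequality, any collection $\mathcal S$ of insignificant cubes satisfies
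\begin{equation}\label{insig}
W_J(y)^{-2}\Big\|\sum_{J'\in\mathcal S}h_{J'}\varphi_y\Big\|_6^6\le K^{5n}K^{-6n}\sum_{J'}X_{J'}(y).
\end{equation}

\emph{Case 1: no three significant centers are $K_1^{-1}$-separated.} Then all significant cubes lie in $O(1)$ cubes $J^*$. The triangle inequality and \eqref{insig} give
$$X_J(y)\lesssim\sum_{J^*}X_{J^*}(y)+\sum_{J'}X_{J'}(y).$$

In the other two cases, fix $K_1^{-1}$-separated significant centers $b_1,b_2,b_3$. Let $V$ be the span of $\Phi(b_1),\Phi(b_2),\Phi(b_3)$. The Gram matrix of these vectors for $\langle\cdot,\cdot\rangle$ has zero diagonal and determinant at least $K_1^{-6}/4$. So $\dim V=3$, and the form has signature $(1,2)$ on $V$. The $\langle\cdot,\cdot\rangle$-orthogonal projection $\pi$ onto $V$ has norm $O_{K_1}(1)$. The null cone of $V$ is carried to a circular cone by a linear map of distortion $O_{K_1}(1)$.

\emph{Case 2: some significant center $b_4$ satisfies $|\Phi(b_1)\wedge\dots\wedge\Phi(b_4)|\ge C'/K$,} where $C'$ is a large dimensional constant. Then the four corresponding cubes $J_1,\dots,J_4$ are transverse, and
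$$X_J(y)\lesssim W_J(y)^4\lesssim_K\prod_{i=1}^4W_{J_i}(y).$$

\emph{Case 3: the remaining case.} Here all constants may depend on $K_1$. Every significant center $b$ satisfies $\dist(\Phi(b),V)\lesssim K^{-1}$. By \eqref{child}, each $\xi$ in the Fourier support of the corresponding $h_{J'}\varphi_y$ obeys
$$\xi_0\sim1,\qquad\xi=\xi_0\Phi(b)+O(K^{-1}),\qquad|\langle\xi,\xi\rangle|\lesssim K^{-2}.$$
Thus $|\xi-\pi\xi|\lesssim K^{-1}$, and
$$\langle\pi\xi,\pi\xi\rangle=\langle\xi,\xi\rangle-\langle\xi-\pi\xi,\xi-\pi\xi\rangle=O(K^{-2}).$$
So $\pi$ maps these supports into the $O(K^{-2})$-neighborhood of the truncated null cone of $V$. The images lie in sectors of angle $O(K^{-1})$, which overlap finitely because the centers are $K^{-1}$-separated. By \eqref{BD} and H\"older's inequality,
$$\Big\|\sum_{J'\text{ significant}}h_{J'}\varphi_y\Big\|_6^6\lesssim K^{\e/2}\Big(\sum_{J'}\|h_{J'}\varphi_y\|_6^2\Big)^3\le K^{\e/2}W_J(y)^2\sum_{J'}X_{J'}(y).$$
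Together with \eqref{insig}, this gives $X_J(y)\lesssim K^{\e/2}\sum_{J'}X_{J'}(y)$.

Adding the three bounds and integrating in $y$ proves \eqref{step}.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
Let $L\ge2$, and let $g$ be the square sum of a $(\de,\ga)$-family with $\ga/\de\le L$. Take a real, even, smooth function $\beta_0$ that equals $1$ on $[-2,2]$ and is supported in $[-4,4]$. Let $\beta(t)=(\beta_0(t)-\beta_0(2t))\Id_{t>0}$, which is supported in $[1,4]$. Since $\wh g$ is supported in $\{|\xi_0|\le2\ga\}$, we have
$$g=\beta_0(D_0/s_0)g+2\operatorname{Re}\sum_{s_0<s\le\ga}\beta(D_0/s)g .$$
Here $s$ runs over the numbers $2^{-i}\ga$, and $s_0$ is the one in $[\de,2\de)$. By \eqref{split} and Lemma \ref{orth}, the first term and the terms with $s<64\de$ have $L^4$ norm $O(\|f\|_8^2)$.

Fix $s\ge64\de$ and put $h=\beta(D_0/s)g$. Choose a dyadic $\rho$ with
$$(\de/s)^{1/2}\le\rho<2(\de/s)^{1/2}.$$
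We stop decoupling at this angle, rather than at $\de/s$. With this choice, the averages needed in Proposition \ref{wd} are themselves averages of square sums. For a cube $\tau$ of side $\rho$, put
$$h_\tau=\sum_{a\in\tau}\beta(D_0/s)g_a,\qquad G_\tau=\sum_{a\in\tau}G_a^s,$$
$$W_\tau(x)=C\int G_\tau\big(x-(sA_\tau)^{-T}y\big)(1+|y|)^{-E}dy,\qquad E=3n+4 .$$

Write $a\in\tau$ as $c+\rho b$, where $c$ is the center of $\tau$. Then $A_\tau^{-1}A_{a,\de}=A_{b,1}A_{0,\de/\rho}$ and $\de/\rho\le s$. So \eqref{support} shows that $\wh{h_\tau}$ is supported in $sA_\tau([1,4]\times[-C_0,C_0]^n)$ for a constant $C_0$. We may therefore replace $\beta(\xi_0/s)$ in the definition of $h_\tau$ by a fixed test function of $(sA_\tau)^{-1}\xi$, still supported in $\{|\xi_0|\le4s\}$. Then \eqref{split} gives $|h_\tau|\le W_\tau$ if $C$ is large. Hence $h_\tau(\cdot/s)$ and $W_\tau(\cdot/s)$ satisfy the hypotheses of Proposition \ref{wd}.

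Translation by $(sA_\tau)^{-T}y$ multiplies a symbol by $e(-y\cdot(sA_\tau)^{-1}\xi)$. For $a\in\tau$, the matrix
$$(sA_\tau)^{-1}A_{a,1}\diag(s,\de,\dots,\de)=A_{b,1}\diag\Big(1,\frac\de{s\rho},\dots,\frac\de{s\rho},\frac\de{s\rho^2}\Big)$$
is bounded, by the choice of $\rho$. Thus, for every cube $I$ of side at least $\rho$ and every $y$, the function
$$\sum_{\tau\subset I}G_\tau\big(\cdot-(sA_\tau)^{-T}y\big)$$
is $O((1+|y|)^{2n+2})$ times a sum of five square sums of $(\de,s)$-families with centers in $I$. Since $\int(1+|y|)^{2n+2-E}dy<\infty$, we can integrate estimates for square sums in $y$. We obtain the following three bounds.

First, the definition of $\bC$ gives
$$\|W\|_4\lesssim\bC(L)\|f\|_8^2 .$$
Second, $3\rho s/\de\le6L^{1/2}$. So Lemma \ref{rescale} and \eqref{lp} give
$$\sum_\tau\int W_\tau^4\lesssim\bC(6L^{1/2})^4\sum_\tau\|f_\tau\|_8^8\lesssim\bC(6L^{1/2})^4\|f\|_8^8 .$$
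Third, let $J$ have side between $K\rho$ and $1/4$. Rescale $J$ by Lemma \ref{rescale}, and apply Lemma \ref{four} with $\nu\sim1/K$. This gives $\mathcal B_J\lesssim_K\|f_J\|_8^8$. By \eqref{lp},
$$\sum_J\mathcal B_J\lesssim_K(\log L)\|f\|_8^8 .$$

H\"older's inequality gives
$$\int|h|^4\le\Big(\int|h|^6W^{-2}\Big)^{2/3}\Big(\int W^4\Big)^{1/3}.$$
Apply Proposition \ref{wd} and the three bounds, and sum over the $O(\log L)$ values of $s$. For every $\e>0$, we conclude that
$$\bC(L)\lesssim_\e1+L^\e\big(1+\bC(6L^{1/2})\big)^{2/3}\,\bC(L)^{1/3}.$$
Let $\alpha$ be the infimum of the exponents $\alpha'\ge0$ for which $\bC(L)\lesssim L^{\alpha'}$. By Lemma \ref{orth}, $\alpha\le1$. The last inequality gives $\alpha\le\alpha/3+\alpha/3$. Hence $\alpha=0$. \qed

\appendix
\section{An example}

We show that \eqref{L8est} fails for $p>8$. The idea is the tangential dilation of wave packets from \cite{GW}. We work in the coordinates of Section \ref{cone}, with $\de$ small.

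Let $\psi\in C_c^\infty((-1,1)^{n-1})$ be real and nonzero. Choose $H\in C_c^\infty$, supported in a small ball inside $\Gamma_1$ around a point of the cone, such that $\int\psi(\xi'/\xi_0)\,\partial_{\xi_1}H(\xi)\,d\xi\ne0$. This is possible since $\partial_1\psi\not\equiv0$. Define $F$ and $G$ by
$$\wh F=\partial_{\xi_1}H,\qquad\wh G(\xi)=\psi(\xi'/\xi_0)\wh F(\xi).$$
Then $G(0)\neq0$, while $|F(y)|\lesssim|y_1|(1+|y|)^{-2}$.

Let $a=(t,0,\dots,0)$, where $t$ runs over the multiples of $10\de$ in a fixed small interval around $0$. Put
$$f(x)=\sum_aF(A_{a,\de}^Tx).$$
Then $\supp\wh f\subset\Gamma_\de$. On $\Gamma_\de$, the multipliers $\psi((\xi'/\xi_0-a)/\de)$ agree with conical bump functions of aperture $O(\de)$. They send $f$ to $G(A_{a,\de}^Tx)$.

With $P(t)=x_0+x_1t+x_nt^2$, the point $y=A_{a,\de}^Tx$ has coordinates
$$y_0=P(t),\qquad y_1=\de P'(t),\qquad y_i=\de x_i\quad(1<i<n),\qquad y_n=\de^2x_n .$$
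For $|u-t|\le\de$, we have $|P(u)|\lesssim|y|$. Also $\int_{t-\de}^{t+\de}|P'|\ge2|y_1|$. Therefore
$$|f(x)|\lesssim\sum_t\int_{t-\de}^{t+\de}\frac{|P'(u)|}{(1+|P(u)|)^2}\,du\lesssim1 ,$$
because $P$ has at most two intervals of monotonicity. Since $\det A_{a,\de}=\de^{n+1}$, we have $\|f\|_1\lesssim\de^{-n-2}$. Hence $\|f\|_p^p\lesssim\de^{-n-2}$.

On the other hand, $\sum_a|G(A_{a,\de}^Tx)|^2\gtrsim\de^{-1}$ on the box
$$|x_0|,|x_1|,|x_n|\le c,\qquad|x_i|\le c/\de\quad(1<i<n),$$
for a small constant $c$. This box has measure $\sim\de^{2-n}$. So the $p$-th power of the constant in the $L^p$ estimate is at least a constant times
$$\de^{-p/2}\,\de^{2-n}\,\de^{n+2}=\de^{4-p/2}.$$
For $p>8$ this is a positive power of $\de^{-1}$, which completes the proof of Theorem \ref{L8}.

\begin{thebibliography}{DFPR}

\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

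\bibitem[BDy]{BDy} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018), 825--867.

\bibitem[BG]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem[CLPY]{CLPY} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, J. Geom. Anal. 36 (2026), article 48.

\bibitem[CR]{CR} R. R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980), 249--254.

\bibitem[Co]{Co} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier 32 (1982), 215--226.

\bibitem[Da]{Da} I. Daubechies, \emph{Orthonormal bases of compactly supported wavelets}, Comm. Pure Appl. Math. 41 (1988), 909--996.

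\bibitem[DFPR]{DFPR} F. Di Plinio, M. Fl\'orez-Amatriain, I. Parissis and L. Roncal, \emph{Pointwise localization and sharp weighted bounds for Rubio de Francia square functions}, arXiv preprint, 2023.

\bibitem[DP]{DP} F. Di Plinio and I. Parissis, \emph{Maximal subspace averages}, Adv. Math. 410 (2022).

\bibitem[Du]{Du} J. Duoandikoetxea, \emph{Fourier Analysis}, Grad. Stud. Math. 29, Amer. Math. Soc., 2001.

\bibitem[GW]{GW} S. Gan and S. Wu, \emph{Square function estimates for conical regions}, arXiv preprint, March 2022.

\bibitem[GIOW]{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem[GWZ]{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. 192 (2020), 551--581.

\bibitem[Ha]{Ha} T. L. J. Harris, \emph{An $L^{4/3}$ $SL_2$ Kakeya maximal inequality}, arXiv:2311.14667.

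\bibitem[HMW]{HMW} R. Hunt, B. Muckenhoupt and R. Wheeden, \emph{Weighted norm inequalities for the conjugate function and Hilbert transform}, Trans. Amer. Math. Soc. 176 (1973), 227--251.

\bibitem[Ku]{Ku} D. S. Kurtz, \emph{Littlewood--Paley and multiplier theorems on weighted $L^p$ spaces}, Trans. Amer. Math. Soc. 259 (1980), 235--254.

\bibitem[RdF]{RdF} J. L. Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoamericana 1 (1985), no. 2, 1--14.

\bibitem[Te]{Te} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.

\end{thebibliography}

\end{document}
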